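\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Penrose inequality for scalar fields with a superpotential\\ via the Dirac operator}
\author{Claude}
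\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be an asymptotically locally hyperbolic spin manifold of dimension $n\geq3$ with minimal boundary. Suppose that $\scal+n(n-1)h^2\geq 2(n-1)|dh|$ for some function $h$ which tends to $1$ at infinity.
We prove the sharp Penrose inequality for every horizon area if the conformal infinity has a parallel spinor. If it has a real Killing spinor, as the round sphere does, we prove it for every area from the Hawking--Page value on.
The curvature condition holds for time-symmetric data of gravity coupled to scalar fields with a superpotential, where the dominant energy condition fails. No symmetry is assumed.
The case $h=1$ gives the Penrose inequality for Calabi--Yau and other supersymmetric black branes in all dimensions.
The proof uses a Callias-type operator whose potential depends on the length of the spinor.
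\end{abstract}

\section{Introduction}

Lower bounds for the mass of a gravitating system have come from two directions.
Witten's spinor argument \cite{Wit} is very tolerant of the matter model. Boucher \cite{Bou} and Townsend \cite{Tow} showed that it even survives scalar potentials which are unbounded below, as long as they derive from a superpotential. However, the spinorial bounds in the presence of a horizon \cite{GHHP,Her} do not give the sharp dependence on its area.
The sharp bound, which is the Penrose inequality, was obtained in the asymptotically flat case by other methods \cite{HI,Bra,BZ,OA1}, under the dominant energy condition.
In this article we show that the Dirac operator does detect the area sharply in the asymptotically hyperbolic setting, and that it keeps its tolerance while doing so.

We first fix the terminology.
Let $n\geq3$ and $k\in\{0,1\}$. Let $(Y,\gamma)$ be a closed connected $(n-1)$-manifold of volume $\omega$ with $\operatorname{Ric}_\gamma=(n-2)k\gamma$, and put
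\[
 V=\sqrt{r^2+k},\qquad b=V^{-2}dr^2+r^2\gamma .
\]
A connected Riemannian manifold $(M,g)$ with compact boundary $\Sigma$ is \emph{asymptotically locally hyperbolic} (ALH) if the complement of a compact set is identified with $(r_0,\infty)\times Y$ and $e=g-b$ satisfies $|e|_b+|\nabla^b e|_b=O(r^{-\alpha})$ for some $\alpha>n/2$.
Given a function $h=1+O(r^{-\alpha})$, the \emph{mass} is $m=\liminf_{r\to\infty}m(r)$, where
\begin{equation}\label{eq:mass}
\begin{gathered}
 m(r)=\frac1{2(n-1)\omega}\int_{\{r\}\times Y}\big(\mathbb U(\nu)+2(n-1)r(h-1)\big),\\
 \mathbb U=V(\dv e-d\tr e)+(\tr e)\,dV-e(\nabla V,\cdot).
\end{gathered}
\end{equation}
Here all operations and the outward unit normal $\nu$ refer to $b$.
If $h=1+o(r^{-n})$, this is the mass of Chru\'sciel and Herzlich \cite{CH}. For the round sphere it is the energy in the given chart, which we are free to choose.

We say that $M$ has \emph{supersymmetric infinity} if it is spin and $Y$, with the induced spin structure, has a non-zero Killing spinor with Killing number $\pm\sqrt k/2$. For $k=0$ this means a parallel spinor.
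The mean curvature $H$ of $\Sigma$ is the divergence of the unit normal pointing into $M$.
Let $A$ be the infimum of the areas of closed hypersurfaces which separate $\Sigma$ from infinity. Thus $A=|\Sigma|$ if $\Sigma$ is outer-minimizing.

The models are the Kottler metrics $(r^2+k-2mr^{2-n})^{-1}dr^2+r^2\gamma$. They satisfy $m=\mu_k(A/\omega)$, where
\[
 \mu_k(a)=\tfrac12\Big(a^{\frac n{n-1}}+k\,a^{\frac{n-2}{n-1}}\Big).
\]
The \emph{Penrose inequality} is the assertion $m\geq\mu_k(A/\omega)$.
Under the hypothesis $\scal\geq-n(n-1)$, versions of it were conjectured by Wang \cite{Wan} and by Chru\'sciel and Simon \cite{CS}.

That hypothesis fails in the theories for which anti-de Sitter asymptotics are mostly studied.
Consider a scalar field $\phi\colon M\to T$ with values in a Riemannian manifold and a continuous potential $U\colon T\to\R$. On a time-symmetric or maximal slice, the constraint equations give
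\begin{equation}\label{eq:constraint}
 \scal\geq|d\phi|^2+2U(\phi).
\end{equation}
In gauged supergravity the vacuum is typically a maximum or a saddle point of $U$, so $\scal$ can be far below $-n(n-1)$.
Engelhardt and Horowitz \cite{EH} nevertheless derived a Penrose inequality from holographic duality.
Folkestad \cite{Fol} then constructed violations for various potentials, but found none for the potentials from string theory which he tested. See \cite{EN} for recent work in this direction.
Supersymmetric potentials have a \emph{superpotential}, by which we mean a locally Lipschitz function $W\colon T\to\R$ with
\begin{equation}\label{eq:super}
 2U\geq(n-1)^2|dW|^2-n(n-1)W^2\quad\text{almost everywhere.}
\end{equation}
These findings suggest that supersymmetry enforces the Penrose inequality. We formulate the Riemannian version as follows.

\begin{conj}\label{conj}
Let $(M,g)$ be ALH with supersymmetric infinity and $H\leq0$. Let $\phi$ be a smooth map satisfying \eqref{eq:constraint}, where $U$ has a superpotential $W$ such that $h=W\circ\phi=1+O(r^{-\alpha})$. Then $m\geq\mu_k(A/\omega)$.
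\end{conj}

\begin{rem}
Suppose that $W$ is smooth and that $\phi$ converges at the rate $O(r^{-\alpha})$ to a critical point with $W=1$. Then $h-1=O(r^{-2\alpha})$, so $m$ is the usual mass.
For slower decay, the term containing $h$ in \eqref{eq:mass} is the contribution of the superpotential to the energy.
\end{rem}

\begin{rem}
Some hypothesis on infinity is needed, even for $m\geq0$. The Horowitz--Myers soliton \cite{HM} has $Y=T^{n-1}$, empty boundary and negative mass. The periodic spin structure of $Y$ does not extend over it.
\end{rem}

To our knowledge, all previous proofs of the sharp inequality for data without symmetry assume $\scal\geq-n(n-1)$ or the dominant energy condition.
A recent preprint of OpenAI \cite{OA2} proves it for maximal data with $n=3$ and spherical infinity.
For other infinities, it is known for graphs over Kottler spaces \cite{dLG,GWWX}. Lee and Neves \cite{LN} treated three-manifolds with non-positive mass aspect. For positive mass their tool, inverse mean curvature flow, does not converge well enough \cite{Nev}.
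For $Y=T^2$, Alaee, Hung and Khuri \cite{AHK} obtained a bound whose constant depends on the solution of an auxiliary equation.

Our main result is stated in terms of the curvature condition that underlies band width estimates.

\begin{thm}\label{thm:main}
Let $(M,g)$ be an ALH manifold of dimension $n\geq3$ with supersymmetric infinity and $H\leq0$. Let $h=1+O(r^{-\alpha})$ be a locally Lipschitz function such that
\begin{equation}\label{eq:star}
 \scal+n(n-1)h^2\geq2(n-1)|dh|\quad\text{almost everywhere.}
\end{equation}
\begin{enumerate}
\item If $k=0$, then $m\geq\frac12(A/\omega)^{\frac n{n-1}}$.
\item If $k=1$ and $A\geq\omega$, then $m\geq\frac12\big((A/\omega)^{\frac n{n-1}}+(A/\omega)^{\frac{n-2}{n-1}}\big)$.
\item If $k=1$ and $A\leq\omega$, then $m\geq A/\omega$.
\end{enumerate}
\end{thm}

The Kottler metrics with $h=1$ attain equality in the first two cases. The boundary may be disconnected, and the topology of $M$ is otherwise arbitrary.

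\begin{cor}\label{cor:sugra}
Conjecture~\ref{conj} holds in all dimensions if $k=0$, and also if $k=1$ and $A\geq\omega$.
\end{cor}
\begin{proof}
Let $\ell=(2U+n(n-1)W^2)^{1/2}/(n-1)$. This function is continuous and bounds $|dW|$, so $|dh|\leq\ell(\phi)|d\phi|$ almost everywhere. By \eqref{eq:constraint},
\[
 \scal+n(n-1)h^2\geq|d\phi|^2+(n-1)^2\ell(\phi)^2\geq2(n-1)|dh|.
\]
Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{ex}
Let $n=3$ and $U=-2-\cosh(\sqrt2\phi)$. This potential is unbounded below and arises from eleven-dimensional supergravity, see \cite{HH}.
The function $W=\cosh(\phi/\sqrt2)$ gives equality in \eqref{eq:super}.
The corollary applies to fields with $\phi=O(r^{-1})$, which includes both fall-off modes of this theory.
\end{ex}

The case $h=1$ is of independent interest.

\begin{cor}\label{cor:brane}
Let $M$ be an ALH spin manifold of any dimension $n\geq3$ with $\scal\geq-n(n-1)$ and $H\leq0$, whose conformal infinity has a non-zero parallel spinor for the induced spin structure. Then $m\geq\frac12(A/\omega)^{n/(n-1)}$.
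\end{cor}

\begin{ex}
This covers every spin manifold $M$ for which $Y$ is a simply connected Calabi--Yau, $G_2$- or $\mathrm{Spin}(7)$-manifold.
It covers flat tori whenever $H_1(Y;\mathbb Z/2)\to H_1(M;\mathbb Z/2)$ is injective, because then every spin structure on $Y$ extends.
The case $k=1$ of Theorem~\ref{thm:main} applies to round spheres and to simply connected Sasaki--Einstein manifolds.
\end{ex}

Condition \eqref{eq:star} also localizes the curvature hypothesis, in the manner of the shielded positive mass theorems \cite{LUY,CZ2}.

\begin{cor}\label{cor:shield}
Let $M$ be ALH with supersymmetric infinity and $H\leq0$. Let $t\colon M\to\R$ be $1$-Lipschitz and negative outside a compact set.
Suppose that $\scal\geq-n(n-1)$ on $\{t\leq0\}$ and $\scal\geq0$ on $\{0<t<2/n\}$.
Then the conclusions of Theorem~\ref{thm:main} hold, with no assumption on the curvature of $\{t\geq2/n\}$.
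\end{cor}
\begin{proof}
Choose $K>1$ with $\scal\geq-n(n-1)K^2$ on $M$. Let $h=1$ for $t\leq0$, let $h=(1-nt/2)^{-1}$ until this reaches $K$, and let $h=K$ afterwards. In the middle range $2|dh|\leq nh^2$, so \eqref{eq:star} holds.
\end{proof}

The method grows out of Zeidler's proof of band width estimates \cite{Zei} and its refinement by Cecchini and Zeidler \cite{CZ1}.
There one adds to the Dirac operator a potential which is a function of a distance. Where the potential is large, its square outweighs its derivative, and the geometry of that region becomes irrelevant.
The function $h$ is a potential of this kind.
Our new step is to let the potential depend also on the length of the spinor, and to make it large where the spinor is short.
In that region the surplus of the square over the derivative bounds the total variation of a function of the length. The coarea formula turns this into a multiple of $A$.
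This step is analogous to the approximation of inverse mean curvature flow by $p$-harmonic functions \cite{AMMO}.

\begin{rem}\label{rem:limits}
The proof bounds the free energy $m-\kappa A/\omega$ from below for each $\kappa>0$. It therefore yields the convex envelope of $\mu_k$.
This is $\mu_0$ itself for $k=0$. For $k=1$ it agrees with $\mu_1$ from the Hawking--Page point $A=\omega$ on \cite{HP}.
For $k=1$ and $0<A<\omega$ our bound is weaker than the conjectured one, and we leave this range open.
We do not classify the cases of equality, and we do not treat general initial data with a marginally trapped boundary.
\end{rem}

Section~\ref{sec:tech} contains an area estimate for compact manifolds, which is the core of the article. Section~\ref{sec:mass} derives Theorem~\ref{thm:main} from it. Two appendices record standard facts on boundary value problems and on the mass integrand.

\section{The quasi-local area estimate}\label{sec:tech}

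Let $N$ be a compact connected Riemannian spin manifold of dimension $n\geq3$. Suppose that $\partial N=\Sigma\sqcup\Gamma$, where both parts are unions of components and $\Gamma\neq\emptyset$.
The unit normal $\nu$ points into $N$ along $\Sigma$ and out of $N$ along $\Gamma$. We write $H=\dv_{\partial N}\nu$ and $p=H/(n-1)$.
Let $A(N)$ be the infimum of the areas of closed hypersurfaces which separate $\Sigma$ from $\Gamma$.
If $F\geq0$ is Lipschitz and equal to a constant $F_0$ near $\Gamma$, then
\begin{equation}\label{eq:coarea}
 F_0\,A(N)\leq\int_N|\nabla F|+\int_\Sigma F .
\end{equation}
For smooth $F$ vanishing on $\Sigma$ this follows from the coarea formula and Sard's theorem. The general case follows by cutting off near $\Sigma$ and smoothing.

Let $S$ be the complex spinor bundle and $D$ the Dirac operator. We denote by $\ip{\cdot}{\cdot}$ the real part of the Hermitian product. Clifford multiplication is skew-adjoint, with $X\cdot X\cdot=-|X|^2$.
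The boundary Dirac operator is $\cD=\sum_{a<n}\nu\cdot e_a\cdot\nabla_{e_a}+H/2$. It is formally self-adjoint and anticommutes with $\nu\cdot$.

We will work with pairs of spinors, and $v=(v_1,v_2)\in[0,\infty)^2$ will stand for their squared lengths. Put
\[
 u=v_1+v_2,\qquad y=v_2-v_1,\qquad w=2\sqrt{v_1v_2}=\sqrt{u^2-y^2}.
\]
For $\kappa>0$ and $v_1v_2>0$ define
\begin{equation}\label{eq:R}
\begin{gathered}
 R_\kappa(v)=\max\Big\{\sqrt{G(x)}+\kappa x^{n-1}\ \Big|\ x\in[0,1],\ G(x)\geq0\Big\},\\
 G(x)=(1-x^n)\Big(u^2-\frac{y^2}{1-x^{n-2}}\Big),
\end{gathered}
\end{equation}
where $G$ is extended smoothly to $x=1$.

\begin{thm}\label{thm:tech}
Let $h\geq0$ be a Lipschitz function on $N$ which satisfies \eqref{eq:star}. Suppose that $p\leq0$ on $\Sigma$, and that $p\geq0$ and $h>0$ on $\Gamma$.
Let $\kappa>0$ and let $\sigma$ be a smooth section of $S|_\Gamma$. At each point of $\Gamma$ put
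\[
 \tau_*=\frac{2\cD\sigma}{(n-1)(h+p)},\qquad B=\big\{\tau\ \big|\ 2(h+p)|\tau-\tau_*|^2\leq\kappa\big\},
\]
and assume that $|\tau|<|\sigma|$ for all $\tau\in B$. Then
\begin{equation}\label{eq:tech}
 \kappa A(N)\leq\int_\Gamma\Big(2(h-p)|\sigma|^2+2(h+p)|\tau_*|^2+\Xi\Big),
\end{equation}
where, with $v(\tau)=(|\sigma+\tau|^2,|\sigma-\tau|^2)$,
\[
 \Xi=\max_{\tau\in B}\Big((R_\kappa-w)\big(h\,v(\tau)\big)-2(h+p)|\tau-\tau_*|^2\Big).
\]
\end{thm}

\begin{rem}
Formula \eqref{eq:R} was found by demanding equality on the Kottler metrics. There $u$ is proportional to the static potential, $\kappa$ is proportional to the surface gravity, and $x$ is the radius of the horizon divided by $r$.
\end{rem}

The proof takes four lemmas. They revolve around the following inequality for $1$-jets of functions of $v$. For $v_1v_2>0$ and $h>0$, let
\[
 \cH(R,R_1,R_2)=\tfrac12\Big((n-1)R(R_1+R_2)-(n-2)(v_1R_1^2+v_2R_2^2)-nh^2u\Big),
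\]
and let $\cC(v,h)\subset\R^3$ be the set of triples with $R\geq hw$ and $\cH\geq0$.
Dividing $\cH$ by $R$, we see that $\cC(v,h)$ is closed, convex and stable under multiplication by numbers $\geq1$.
Moreover, $\cC(v+z,h)\subset\cC(v,h)$ for $z\in[0,\infty)^2$.
For a function $R$, the subscript $i$ denotes $\partial/\partial v_i$, and its \emph{jet} is $(R,R_1,R_2)$.

We also need the function
\[
 \Phi_\kappa(y)=\max_{\xi\geq0}\Big(\kappa\xi^{n-1}-\tfrac12\big(\xi^n+y^2\xi^{n-2}\big)\Big),
\]
which is even, non-negative, bounded and continuous.

\begin{lem}\label{lem:R}
The function $R_\kappa$ is locally Lipschitz on $(0,\infty)^2$ and satisfies
\begin{equation}\label{eq:Rbounds}
 \kappa\Big(1-\frac{y^2}{u^2}\Big)^{\frac{n-1}{n-2}}\leq R_\kappa,\qquad
 0\leq R_\kappa-w\leq\min\{\kappa,\ w^{1-n}\Phi_\kappa(y)\}.
\end{equation}
Wherever it is differentiable, its jet lies in $\cC(v,1)$ and $0\leq\sum_iv_i\partial_iR_\kappa\leq u$.
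\end{lem}
\begin{proof}
Write $F=\sqrt G+\kappa x^{n-1}$.
The quotient $(1-x^n)/(1-x^{n-2})$ is non-decreasing on $[0,1]$. Hence $G'\leq-nx^{n-1}u^2$, and $G$ has a single zero, namely $x_1=(1-y^2/u^2)^{1/(n-2)}$.
The values $x=x_1$ and $x=0$ give the lower bounds in \eqref{eq:Rbounds}.
From $G\leq w^2-x^nw^2-x^{n-2}y^2$ we obtain
\[
 F-w\leq\kappa x^{n-1}-\frac{x^nw^2+x^{n-2}y^2}{2w}.
\]
This gives both upper bounds, the second after substituting $\xi=xw$.

As $x\to x_1$ we have $\partial_xF\to-\infty$, locally uniformly in $v$. So $R_\kappa$ is locally the maximum of a compact family of smooth functions, and hence locally Lipschitz.
At a point of differentiability, its jet is that of $F$ for any maximizing $x$, and $x\,\partial_xF=0$ there.

We compute in the coordinates $(u,y)$. We have
\[
 F_u=\frac{(1-x^n)u}{\sqrt G},\qquad F_y=-\frac{(1-x^n)y}{(1-x^{n-2})\sqrt G}.
\]
It follows that
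\begin{align*}
 uF_u+yF_y&=\sqrt G, & F_u^2&=1-x^n+(1-x^{n-2})F_y^2,\\
 yF_u&=-(1-x^{n-2})uF_y, & xF_u\,\partial_x\sqrt G&=-\tfrac u2\big(nx^n+(n-2)x^{n-2}F_y^2\big).
\end{align*}
The first identity shows that $\sum_iv_i\partial_iR_\kappa=\sqrt G\in[0,u]$.
Since $F_1=F_u-F_y$ and $F_2=F_u+F_y$, the four identities give, for $h=1$,
\begin{align*}
 \cH&=(n-1)FF_u-\tfrac{n-2}2\big(uF_u^2+uF_y^2+2yF_uF_y\big)-\tfrac n2u\\
 &=u\big(\tfrac n2(F_u^2-1)-\tfrac{n-2}2F_y^2\big)+yF_uF_y+(n-1)\kappa x^{n-1}F_u\\
 &=-\tfrac u2\big(nx^n+(n-2)x^{n-2}F_y^2\big)+(n-1)\kappa x^{n-1}F_u
 =F_u\,x\,\partial_xF=0.\qedhere
\end{align*}
\end{proof}

In the next three lemmas we keep the boundary hypotheses of Theorem~\ref{thm:tech}. We assume in addition that $h$ is smooth, takes values in a compact interval $I\subset(0,\infty)$, and satisfies
\begin{equation}\label{eq:strict}
 \frac{\scal}{2(n-1)}+\frac n2h^2-|dh|\geq c\quad\text{for a constant }c>0.
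\end{equation}

\begin{defi}
Let $\delta\geq0$. A smooth bounded function $Q(v,h)$ on $[0,\infty)^2\times I$ is \emph{$\delta$-admissible} if, for $v_1v_2>0$, the function $R=\sqrt{v_1v_2}\,Q$ has its jet in $\cC(v,h)$ and satisfies $|\partial_hR|\leq u+2\delta$.
\end{defi}

The $\delta$-admissible functions form a convex set. It contains $Q=2h$, for which $R=hw$ and $\cH=0$.

For a pair of spinor fields $\psi=(\psi_1,\psi_2)$ we set $v_i=|\psi_i|^2$ and define a vector field $J$ by $\ip JX=\ip{X\cdot\psi_1}{\psi_2}$. Note that $|J|^2\leq v_1v_2$.
Our equation is
\begin{equation}\label{eq:Dirac}
 D\psi_1=\cN_1:=\tfrac n4Q\psi_2+\tfrac12Q_1\,J\cdot\psi_1,\qquad
 D\psi_2=\cN_2:=-\tfrac n4Q\psi_1+\tfrac12Q_2\,J\cdot\psi_2,
\end{equation}
where $Q$ and its derivatives are evaluated at $(v,h)$. For $Q=2h$ this is a linear Callias equation.

To state the Weitzenb\"ock formula for \eqref{eq:Dirac}, let $P_X\psi_i=\nabla_X\psi_i+\frac1nX\cdot D\psi_i$ be the twistor operator. Define spinor-valued one-forms $T_i$ and a vector field $Z$ by
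\begin{align*}
 T_i(X)&=P_X\psi_i+\tfrac{n-1}2Q_i\big(\ip XJ\psi_i+\tfrac1nX\cdot J\cdot\psi_i\big),\\
 \ip ZX&=\tfrac2{n-1}\sum_i\ip{\nabla_X\psi_i+X\cdot D\psi_i}{\psi_i}+Q\ip JX.
\end{align*}

\begin{lem}\label{lem:identity}
Let $Q$ be $\delta$-admissible and let $\psi$ be a smooth solution of \eqref{eq:Dirac}. Then
\begin{equation}\label{eq:divZ}
 \dv Z\geq\tfrac2{n-1}\big(|T_1|^2+|T_2|^2\big)+\cE+cu-2\delta|dh|,
\end{equation}
where
\[
 \cE=\tfrac n8(Q^2-4h^2)u+\tfrac12|J|^2\Big(Q(Q_1+Q_2)-(n-2)\sum_iv_iQ_i^2\Big)\geq0 .
\]
More precisely, where $v_1v_2>0$ we have
\begin{equation}\label{eq:Emin}
 \cE\geq\min\big\{\tfrac n2u(R^2/w^2-h^2),\ \cH\big\}.
\end{equation}
Moreover, the vector field $\eta$ given by $\ip\eta X=\sum_i\ip{T_i(X)}{\psi_i}$ satisfies
\begin{equation}\label{eq:gradu}
 \nabla u=2\eta+\Big(Q-(n-2)\sum_iv_iQ_i\Big)J,\qquad|\eta|^2\leq\tfrac{n-1}n\,u\,\big(|T_1|^2+|T_2|^2\big).
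\end{equation}
\end{lem}
\begin{proof}
We use the Schr\"odinger--Lichnerowicz formula and $|\nabla\psi_i|^2=|P\psi_i|^2+\frac1n|D\psi_i|^2$. They give
\[
 \dv(Z-QJ)=\sum_i\Big(\tfrac2{n-1}|P\psi_i|^2-\tfrac2n|D\psi_i|^2\Big)+\frac{\scal}{2(n-1)}u.
\]
Next, $\dv J=\ip{D\psi_1}{\psi_2}-\ip{\psi_1}{D\psi_2}$ and
\begin{equation}\label{eq:dv}
 dv_i(X)=2\ip{P_X\psi_i}{\psi_i}+\tfrac2n\ip{D\psi_i}{X\cdot\psi_i}.
\end{equation}
Therefore
\[
 \dv(QJ)=\sum_i\Big(\tfrac4n\ip{D\psi_i}{\cN_i}+2Q_i\ip{P_J\psi_i}{\psi_i}\Big)+\partial_hQ\,dh(J).
\]
For a vector $X'$, the one-form $X\mapsto\ip X{X'}\psi_i+\frac1nX\cdot X'\cdot\psi_i$ is the orthogonal projection of $X'\otimes\psi_i$ to the kernel of Clifford multiplication. Its squared norm is $\frac{n-1}n|X'|^2v_i$, and $P\psi_i$ lies in that kernel. Hence
\[
 \tfrac2{n-1}|T_i|^2=\tfrac2{n-1}|P\psi_i|^2+2Q_i\ip{P_J\psi_i}{\psi_i}+\tfrac{(n-1)^2}{2n}|J|^2v_iQ_i^2 .
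\]
Since $\ip{J\cdot\psi_1}{\psi_2}=|J|^2=-\ip{J\cdot\psi_2}{\psi_1}$, we also have
\[
 \tfrac2n\sum_i|\cN_i|^2=\tfrac n8Q^2u+\tfrac12|J|^2Q(Q_1+Q_2)+\tfrac1{2n}|J|^2\sum_iv_iQ_i^2.
\]
Adding these formulas and inserting $D\psi_i=\cN_i$ yields
\[
 \dv Z=\tfrac2{n-1}\sum_i|T_i|^2+\cE+\Big(\frac{\scal}{2(n-1)}+\frac n2h^2\Big)u+\partial_hQ\,dh(J).
\]
The last term is at most $(u+2\delta)|dh|$ in absolute value. So \eqref{eq:strict} implies \eqref{eq:divZ}.

The expression $\cE$ is affine in $|J|^2\in[0,v_1v_2]$. At the left endpoint it equals $\frac n2u(R^2/w^2-h^2)$. At the right endpoint it equals $\cH$, as one sees by substituting $\sqrt{v_1v_2}\,Q_i=R_i-R/(2v_i)$.
This proves \eqref{eq:Emin}, and $\cE\geq0$ follows by continuity.

Finally, \eqref{eq:dv} and \eqref{eq:Dirac} give
\[
 dv_i(X)=2\ip{P_X\psi_i}{\psi_i}+\big(\tfrac12Q+\tfrac1nv_iQ_i\big)\ip JX
 =2\ip{T_i(X)}{\psi_i}+\big(\tfrac12Q-(n-2)v_iQ_i\big)\ip JX .
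\]
As $T_i$ lies in the kernel of Clifford multiplication, $|\ip{T_i(X)}{\psi_i}|^2\leq\frac{n-1}n|X|^2v_i|T_i|^2$. Summing over $i$ gives \eqref{eq:gradu}.
\end{proof}

We impose the boundary conditions
\begin{equation}\label{eq:BC}
 \psi_2=\nu\cdot\psi_1\ \text{ on }\Sigma,\qquad\psi_1-\nu\cdot\psi_2=2\sigma\ \text{ on }\Gamma.
\end{equation}
The second one says that $\psi_1=\sigma+\tau$ and $\psi_2=\nu\cdot(\sigma-\tau)$ for some spinor field $\tau$ along $\Gamma$.
Along $\partial N$ we have $\nabla_\nu+\nu\cdot D=\cD-H/2$, and $\cD$ anticommutes with $\nu\cdot$. It follows that
\begin{equation}\label{eq:Sigma}
 \ip Z\nu=-pu+R\geq R\geq0\quad\text{on }\Sigma,
\end{equation}
where $R$ is evaluated at $v=(u/2,u/2)$. Using the self-adjointness of $\cD$, we similarly obtain
\begin{align}
 \int_\Gamma\ip Z\nu&=\int_\Gamma\Big(\tfrac8{n-1}\ip{\cD\sigma}\tau-2p(|\sigma|^2+|\tau|^2)+Q(|\sigma|^2-|\tau|^2)\Big)\notag\\
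 &=\int_\Gamma\Big(2(h-p)|\sigma|^2+2(h+p)|\tau_*|^2+\Xi_Q\Big),\label{eq:Gamma}
\end{align}
where
\[
 \Xi_Q=(Q-2h)(|\sigma|^2-|\tau|^2)-2(h+p)|\tau-\tau_*|^2.
\]
Since $Q\geq2h$, the first term of $\Xi_Q$ is non-positive if $|\tau|\geq|\sigma|$. Otherwise it is at most $R-hw$, and also at most $|\sigma|^2\sup Q$.

\begin{lem}\label{lem:exist}
For every $\delta$-admissible $Q$, the problem \eqref{eq:Dirac}, \eqref{eq:BC} has a smooth solution.
\end{lem}
\begin{proof}
Consider the Callias operator
\[
 \mathcal B\psi=\big(D\psi_1-\tfrac n2h\psi_2,\ -D\psi_2-\tfrac n2h\psi_1\big)
\]
with the boundary conditions \eqref{eq:BC} for $\sigma=0$. By Lemma~\ref{lem:BVP}, it is self-adjoint with compact resolvent and its kernel is smooth.
An element of the kernel solves \eqref{eq:Dirac} for the $0$-admissible function $2h$. By \eqref{eq:divZ}, \eqref{eq:Sigma} and \eqref{eq:Gamma}, it satisfies $c\int_Nu\leq0$.
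Hence $\mathcal B$ is invertible. In particular, there is a smooth $\psi^0$ which satisfies \eqref{eq:BC} and $\mathcal B\psi^0=0$.

Equation \eqref{eq:Dirac} reads $\mathcal B\psi=\mathcal F(\psi)$, where $\mathcal F=(\cN_1-\frac n2h\psi_2,\,-\cN_2-\frac n2h\psi_1)$. We claim that $|\mathcal F(\psi)|\leq C|\psi|$.
Put $q^2=v_1v_2\sum_iv_iQ_i^2$. The inequality $\cH\geq0$ and the Cauchy--Schwarz inequality give
\[
 (n-2)q^2\leq v_1v_2\,Q(Q_1+Q_2)+\tfrac n4Q^2u\leq Q\sqrt u\,q+\tfrac n4Q^2u.
\]
As $Q$ is bounded, $q\leq C\sqrt u$. Since $|Q_i\,J\cdot\psi_i|\leq q$, the claim follows.

Consequently $K(\chi)=\mathcal B^{-1}\mathcal F(\psi^0+\chi)$ is a continuous compact self-map of $L^2$.
Suppose that $\chi=tK(\chi)$ with $t\in[0,1]$. Then $\psi=\psi^0+\chi$ is smooth by Lemma~\ref{lem:BVP}.
The right-hand side of \eqref{eq:Dirac} is linear in $Q$. So $\psi$ solves \eqref{eq:Dirac}, \eqref{eq:BC} for the $\delta$-admissible function $(1-t)2h+tQ$.
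Integrating \eqref{eq:divZ} gives
\[
 c\int_Nu\leq\int_\Gamma\ip Z\nu+2\delta\int_N|dh|.
\]
By \eqref{eq:Gamma} and the remark after it, the right-hand side is bounded independently of $t$ and $\psi$.
The Leray--Schauder theorem \cite[Theorem~11.3]{GT} now provides a fixed point of $K$.
\end{proof}

It remains to choose $Q$. The function $R_\kappa$ is not smooth, and it does not tend to zero at the origin. We therefore mollify it and cut it off with a small power of $w$. The cut-off is what produces the area.

\begin{lem}\label{lem:potential}
Let $0<\delta<1/6$ and $u_*>0$. There exist a $\delta$-admissible $Q$ and a Lipschitz function $f\colon[0,\infty)\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item $R(v,h)\leq\sup_{z\in(0,\delta)^2}R_\kappa(h(v+z))$.
\item On $[u_*,\infty)$, the function $f$ is a constant $\geq(1-6\delta)\kappa$.
\item $R\geq f(u)$ whenever $v_1=v_2$.
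\item Every smooth solution of \eqref{eq:Dirac} satisfies $\dv Z\geq|\nabla f(u)|-2\delta|dh|$ almost everywhere.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Mollification.}
Let $\zeta$ be a smooth probability density with compact support in $(0,\delta)^2$. Choose the support so close to the diagonal that the first lower bound in \eqref{eq:Rbounds} exceeds $(1-\delta)\kappa$ on it. Set
\[
 \widetilde R(v,h)=\int R_\kappa(h(v+z))\,\zeta(z)\,dz .
\]
This function is smooth and positive on $[0,\infty)^2\times I$.
By Lemma~\ref{lem:R} and scaling, the jet of $v\mapsto R_\kappa(hv)$ lies in $\cC(v,h)$ almost everywhere.
The set $\cC(v,h)$ is closed, convex and contains $\cC(v+z,h)$. So it contains the jet of $\widetilde R$.
The last assertion of Lemma~\ref{lem:R} gives $0\leq\partial_h\widetilde R\leq u+2\delta$.

Put $L=\max I/\delta$. Since $\widetilde R(0,h)>(1-\delta)\kappa$, we can choose $u_0\in(0,u_*)$ such that $Lu_0\leq\delta\kappa$ and $\widetilde R\geq(1-\delta)\kappa$ for $u\leq u_0$.

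\emph{The cut-off.}
Define $\Lambda$ by $\Lambda u_0^\delta=(1-4\delta)\kappa$. For $\lambda>0$ let
\[
 \rho(t)=Lt+\Lambda t\,(t^2+\lambda^2)^{\frac{\delta-1}2},\qquad
 f(t)=(1-2\delta)\,\delta\int_0^{\min\{t,u_0\}}\frac{\rho(s)}s\,ds .
\]
As $\lambda\to0$, the limit of $f(u_0)$ is at least $(1-2\delta)(1-4\delta)\kappa$. We fix $\lambda$ so small that (2) holds.
Note that $\beta=t\rho'/\rho$ lies in $[\delta,1]$. In particular, $f\leq\rho$ and $\rho(t)/t$ is non-increasing.

Let $R$ be $\rho(w)$ times a constant $\geq1$. Then $R_i=\beta R/(2v_i)$ and $h\leq\delta R/w$. Therefore
\begin{equation}\label{eq:Hrho}
 \tfrac n2u\Big(\frac{R^2}{w^2}-h^2\Big)\geq\cH=\frac u2\Big(\beta\big(2(n-1)-(n-2)\beta\big)\frac{R^2}{w^2}-nh^2\Big)\geq(n-1)\delta(1-\delta)\frac{uR^2}{w^2}.
\end{equation}
In particular, the jet of $\rho(w)$ lies in $\cC(v,h)$.

\emph{Interpolation.}
Let $\theta$ be smooth, concave and non-decreasing, with $\theta(t)=t$ for $t\leq1$ and $\theta(t)=1+\delta$ for $t\geq1+2\delta$. Define
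\[
 R=\rho(w)\,\theta\big(\widetilde R/\rho(w)\big),\qquad Q=2R/w.
\]
Near the set $\{v_1v_2=0\}$ we have $Q=2(1+\delta)\rho(w)/w$, which is a smooth function of $v_1v_2$. Everywhere, $Q$ is at most this bounded function.
The jet of $R$ is $a_1$ times the jet of $\widetilde R$ plus $a_2$ times the jet of $\rho(w)$. Here $a_1=\theta'(t)$ and $a_2=\theta(t)-t\theta'(t)$, evaluated at $t=\widetilde R/\rho$.
By concavity, $0\leq a_1\leq1$, $a_2\geq0$ and $a_1+a_2\geq\theta(1)=1$. So the jet of $R$ lies in $\cC(v,h)$. Also $\partial_hR=a_1\partial_h\widetilde R$.
Thus $Q$ is $\delta$-admissible, and (1) follows from $R\leq\widetilde R$.

For $u\leq u_0$ we have $(1+2\delta)\rho(w)\leq(1+2\delta)(1-3\delta)\kappa\leq\widetilde R$. Hence
\[
 R=(1+\delta)\rho(w)\quad\text{for }u\leq u_0.
\]
This gives (3) for $u\leq u_0$. It follows for larger $u$ because $\cH\geq0$ forces $R_1+R_2>0$.

\emph{Proof of \textup{(4)}.}
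Almost everywhere on $\{u\geq u_0\}$ we have $\nabla f(u)=0$, and \eqref{eq:divZ} suffices. On $\{u<u_0\}$ we must show that
\begin{equation}\label{eq:gain}
 f'(u)|\nabla u|\leq\tfrac2{n-1}\big(|T_1|^2+|T_2|^2\big)+\cE .
\end{equation}
Express $\nabla u$ by \eqref{eq:gradu}. Then both sides are continuous functions of the values of $\psi_i$ and $P\psi_i$ at a point, so we may assume that $v_1v_2>0$.
We have $v_iQ_i=(\beta-1)Q/2$ and $Q|J|\leq R$. Hence \eqref{eq:gradu} gives $|\nabla u|\leq2|\eta|+(n-1)R$.
Since $w\leq u$, we also have $f'(u)\leq(1-2\delta)\delta R/w$. It follows that
\begin{align*}
 f'(u)|\nabla u|&\leq\frac{2n}{(n-1)^2}\frac{|\eta|^2}u+\frac{(n-1)^2}{2n}u\,f'(u)^2+(n-1)f'(u)R\\
 &\leq\frac2{n-1}\sum_i|T_i|^2+(n-1)\delta\Big(\frac\delta2+1-2\delta\Big)\frac{uR^2}{w^2}.
\end{align*}
By \eqref{eq:Emin} and \eqref{eq:Hrho}, the last term is at most $\cE$. This proves \eqref{eq:gain}.
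\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
We first reduce to the case \eqref{eq:strict}.
The function $\ell=\scal/(2(n-1))+nh^2/2$ is continuous, and $|dh|\leq\ell$ almost everywhere. Given a small $\varepsilon>0$, mollification yields a smooth $h'$ with $|h'-h|\leq\varepsilon^2$ and $|dh'|\leq\ell+\varepsilon^2$.
Then $h'+2\varepsilon\geq h+\varepsilon$, so $h'+2\varepsilon$ is positive and satisfies \eqref{eq:strict} with $c=(n/2-1)\varepsilon^2$.
The hypothesis on $B$ is open and the right-hand side of \eqref{eq:tech} is continuous under uniform changes of $h$. So we may assume that $h$ is smooth, positive and satisfies \eqref{eq:strict}.

Let $0<\delta<1/6$. Take $Q$ and $f$ from Lemma~\ref{lem:potential} with $u_*=\min_\Gamma|\sigma|^2$, and take $\psi$ from Lemma~\ref{lem:exist}.
On $\Gamma$ we have $u\geq2|\sigma|^2>u_*$. So $f(u)$ is a constant $\geq(1-6\delta)\kappa$ near $\Gamma$.
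By \eqref{eq:coarea}, Lemma~\ref{lem:potential}, \eqref{eq:Sigma} and the divergence theorem,
\[
 (1-6\delta)\kappa A(N)\leq\int_N|\nabla f(u)|+\int_\Sigma f(u)\leq\int_\Gamma\ip Z\nu+2\delta\int_N|dh|.
\]
In view of \eqref{eq:Gamma}, it remains to show that $\Xi_Q\leq\Xi+o(1)$ as $\delta\to0$, uniformly in the point of $\Gamma$ and in $\tau$. Note that $\Xi\geq0$, as $\tau_*\in B$.

If $|\tau|\geq|\sigma|$, then $\Xi_Q\leq0$.
If $|\tau|<|\sigma|$, then $v(\tau)$ stays bounded. So Lemma~\ref{lem:potential}(1) and \eqref{eq:Rbounds} give $R-hw\leq\kappa+o(1)$. For $\tau\notin B$ this implies $\Xi_Q\leq o(1)$.
For $\tau\in B$, the point $v(\tau)$ stays in a compact subset of $(0,\infty)^2$, near which $R_\kappa$ is continuous. Hence $R-hw\leq(R_\kappa-w)(hv(\tau))+o(1)$, and so $\Xi_Q\leq\Xi+o(1)$.
\end{proof}

\section{Mass and free energy}\label{sec:mass}

We now apply Theorem~\ref{thm:tech} to an exhaustion. The result is the free energy bound announced in Remark~\ref{rem:limits}.

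\begin{thm}\label{thm:free}
Under the hypotheses of Theorem~\ref{thm:main}, every $\kappa>0$ satisfies
\[
 m-\kappa A/\omega\geq-\Phi_\kappa(\sqrt k)=\min_{a\geq0}\big(\mu_k(a)-\kappa a\big).
\]
\end{thm}
\begin{proof}
Replacing $h$ by $|h|$, we may assume that $h\geq0$.
For large $r$, let $N$ be the compact part of $M$ bounded by $\Sigma$ and $\Gamma=\{r\}\times Y$. Then $A\leq A(N)$.
Let $\sigma$ be the transplanted Killing spinor of Lemma~\ref{lem:asymp}, normalized by $|\sigma|^2=(V+r)/4$.
We use the notation $t$ and $\dot p=p-V/r$ of that lemma.

We have $h+p=1+V/r+O(r^{-\alpha})$, and hence $2|\sigma|^2/(h+p)=\frac r2(1+O(r^{-\alpha}))$. By \eqref{eq:Dsigma}, $|\tau_*|\to0$.
The radius of $B$ is bounded, while $|\sigma|\to\infty$. So Theorem~\ref{thm:tech} applies for large $r$.

\emph{The main term.}
Since $V^2=r^2+k$, formula \eqref{eq:Dsigma} gives
\begin{align*}
 2(h-p)|\sigma|^2+2(h+p)|\tau_*|^2
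 &=\frac{2|\sigma|^2}{h+p}\Big(h^2-p^2+\frac{4|\cD\sigma|^2}{(n-1)^2|\sigma|^2}\Big)\\
 &=r(h-1)-V\dot p-\frac{k\,t}{2(n-1)r}+O(r^{1-2\alpha}).
\end{align*}
This is $O(r^{1-\alpha})$, and the area elements of $g$ and $b$ on $\Gamma$ differ by a factor $1+O(r^{-\alpha})$. By \eqref{eq:U}, its integral over $\Gamma$ is $\omega\,m(r)+O(r^{n-2\alpha})$. The error tends to zero.

\emph{The term $\Xi$.}
Let $\tau\in B$. Then $w=2|\sigma+\tau||\sigma-\tau|=r(1+o(1))$ and $y=-4\ip\sigma\tau$.
By \eqref{eq:Dsigma} and $\alpha>1$, the value $y_*=-4\ip\sigma{\tau_*}$ converges uniformly to $-\sqrt k$.
Moreover, $|y-y_*|\leq4|\sigma||\tau-\tau_*|$. Hence, by \eqref{eq:Rbounds}, the quantity maximized in $\Xi$ is at most
\[
 (1+o(1))\,r^{1-n}\,\Phi_\kappa(hy)-c_0\,r^{-1}|y-y_*|^2
\]
for some $c_0>0$ independent of $r$.
If $|y-y_*|\geq r^{-1/4}$, this is negative for large $r$, because $\Phi_\kappa$ is bounded and $n\geq3$. Otherwise $\Phi_\kappa(hy)=\Phi_\kappa(\sqrt k)+o(1)$.
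Thus $\int_\Gamma\Xi\leq\omega\,\Phi_\kappa(\sqrt k)+o(1)$.

Altogether, $\kappa A\leq\omega\,m(r)+\omega\,\Phi_\kappa(\sqrt k)+o(1)$, which is the claimed inequality. The second expression for the bound is the substitution $a=\xi^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a_0=A/\omega$. By Theorem~\ref{thm:free}, $m$ is at least the value at $a_0$ of any affine function with positive slope which lies below $\mu_k$ on $[0,\infty)$.

The function $\mu_0$ is convex and increasing. Its tangent lines give (1), after a limit if $a_0=0$.

For $k=1$ we have $\mu_1(a)\geq a$ by the inequality of arithmetic and geometric means. This gives (3).
Moreover, $\mu_1(1)=\mu_1'(1)=1$. With $\xi=a^{1/(n-1)}$ we have
\[
 \mu_1'(a)=\frac{n\xi+(n-2)\xi^{-1}}{2(n-1)},
\]
which is increasing for $\xi\geq1$.
So the function which equals $a$ on $[0,1]$ and $\mu_1(a)$ on $[1,\infty)$ is convex and lies below $\mu_1$. Its tangent line at $a_0\geq1$ gives (2).
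\end{proof}

\appendix

\section{The boundary value problem}

\begin{lem}\label{lem:BVP}
Let $h$ be smooth. The operator $\mathcal B$, defined on the $H^1$-sections which satisfy \eqref{eq:BC} with $\sigma=0$, is self-adjoint with compact resolvent.
Let $\mathcal F$ be a smooth fibre-preserving map with $|\mathcal F(\psi)|\leq C|\psi|$, and let $\sigma$ be smooth. Then every $H^1$-solution of $\mathcal B\psi=\mathcal F(\psi)$ and \eqref{eq:BC} is smooth.
\end{lem}
\begin{proof}
The operator $\mathcal B$ is a formally self-adjoint operator of Dirac type for the Clifford action $c(X)=\operatorname{diag}(X\cdot,-X\cdot)$.
Along $\partial N$, the map $(\psi_1,\psi_2)\mapsto(-\nu\cdot\psi_2,\nu\cdot\psi_1)$ is a self-adjoint involution. It anticommutes with $c(\nu)$ and commutes with $c(X)$ for tangential $X$.
The homogeneous conditions \eqref{eq:BC} require $\psi$ to lie in its $+1$-eigenbundle along $\Sigma$ and in its $-1$-eigenbundle along $\Gamma$.
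Such a chirality condition is local, satisfies the Lopatinski--Shapiro condition and is self-adjoint, see \cite{BB,CZ1}. This gives the first statement.

For the second, subtract a smooth section with the given boundary data. The $L^q$-theory for elliptic boundary value problems \cite{ADN} shows that $\psi\in L^q$ implies $\psi\in W^{1,q}$ for $2\leq q<\infty$.
After finitely many Sobolev embeddings, $\psi$ is H\"older continuous. Schauder theory then gives smoothness.
\end{proof}

\section{Expansions on coordinate hypersurfaces}

Let $\Gamma=\{r\}\times Y$. Denote by $e^T$ the restriction of $e$ to $\Gamma$ and by $t$ its trace with respect to $r^2\gamma$. Put $\dot p=p-V/r$, where $p$ refers to $g$. Both $t$ and $\dot p$ are $O(r^{-\alpha})$.

\begin{lem}\label{lem:asymp}
With integrals taken with respect to $b$,
\begin{equation}\label{eq:U}
 \frac1{2(n-1)}\int_\Gamma\mathbb U(\nu)=\int_\Gamma\Big(-V\dot p-\frac{k\,t}{2(n-1)r}\Big)+O(r^{n-2\alpha}).
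\end{equation}
If $M$ has supersymmetric infinity, there is a section $\sigma$ of $S|_\Gamma$ of constant non-zero length such that
\begin{equation}\label{eq:Dsigma}
\begin{gathered}
 \Big|\cD\sigma-\frac{(n-1)\sqrt k}{2r}\sigma\Big|=O(r^{-\alpha})|\sigma|,\\
 \frac{4|\cD\sigma|^2}{(n-1)^2|\sigma|^2}=\frac k{r^2}\Big(1-\frac t{n-1}\Big)+O(r^{-2\alpha}).
\end{gathered}
\end{equation}
\end{lem}
\begin{proof}
For $b$, the second fundamental form of $\Gamma$ is $V/r$ times the metric, and $dV(\nu)=r$. Let $e_\nu$ be the restriction of $e(\nu,\cdot)$ to $\Gamma$, and put $H_b=(n-1)V/r$.
The variation of the mean curvature and the tangential splitting of the divergence give
\begin{align*}
 (n-1)\dot p&=\tfrac12\partial_\nu t-\dv_\Gamma e_\nu-\tfrac12H_b\,e(\nu,\nu)+O(r^{-2\alpha}),\\
 (\dv e-d\tr e)(\nu)&=\dv_\Gamma e_\nu+H_b\,e(\nu,\nu)-\tfrac Vr\,t-\partial_\nu t .
\end{align*}
Therefore $\mathbb U(\nu)=-2(n-1)V\dot p-V\dv_\Gamma e_\nu-kt/r+O(r^{1-2\alpha})$. Integration gives \eqref{eq:U}.

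With the Clifford multiplication $X*=\nu\cdot X\cdot$, the bundle $S|_\Gamma$ consists of one or two copies of the spinor bundle of $\Gamma$, and $\cD$ is the intrinsic Dirac operator.
Put $q=\sqrt k/r$. For the metric $r^2\gamma$ there is a non-zero section with $\nabla^\Gamma_X\sigma=-\frac q2X*\sigma$. The sign can be arranged by multiplying with $\nu$. This section has constant length and eigenvalue $(n-1)q/2$.

We transplant $\sigma$ to the metric $r^2\gamma+e^T$ by the fibrewise isometry of Bourguignon and Gauduchon \cite{BG}. Their formula for the variation of the Dirac operator gives
\begin{align*}
 \cD\sigma-\tfrac{(n-1)q}2\sigma
 &=-\tfrac12\sum_ae_a*\nabla^\Gamma_{e^T(e_a)}\sigma+\tfrac14(dt-\dv_\Gamma e^T)*\sigma+O(r^{-2\alpha})|\sigma|\\
 &=-\tfrac q4\,t\,\sigma+\tfrac14(dt-\dv_\Gamma e^T)*\sigma+O(r^{-2\alpha})|\sigma|.
\end{align*}
The second term is $O(r^{-\alpha})|\sigma|$ and is orthogonal to $\sigma$. Both formulas in \eqref{eq:Dsigma} follow.
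\end{proof}

\end{document}
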